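\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\tH}{\widetilde{\mathcal H}}
\DeclareMathOperator{\Aut}{Aut}
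\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\title[Points on $n$-gonal curves in every characteristic]{The distribution of the number of points on $n$-gonal curves over $\F_q$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ and every $q$ that is large in terms of $n$, we find the limiting distribution of the number of $\F_q$-points on a random $n$-gonal curve with monodromy group $S_n$. There is no condition on the characteristic. We deduce this from Bhargava's conjecture on counting $S_n$-extensions, which we prove over every global function field whose constant field is large in terms of $n$ and the genus. We obtain the predicted constant, and allow arbitrary local conditions, tame or wild, at finitely many places. The main new input is an algebraic proof of homological stability for spaces of degree $n$ covers, which makes no use of characteristic $0$.
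\end{abstract}

\maketitle

\section{Introduction}

How many rational points does a curve over $\F_q$ have, when it is drawn at random from a family of growing genus? For curves with a degree $n$ map to $\P^1$, the answer is due to Kurlberg and Rudnick \cite{KR} for $n=2$ and to Wood \cite{Wood} for $n=3$. Wood also conjectured an answer for every $n$, for curves with monodromy group $S_n$ in characteristic $p>n$, by translating Bhargava's heuristics for number fields \cite{Bh}. The cases $n=4,5$ follow from the work of Bhargava, Shankar and Wang \cite{BSW}. For $n>5$ the successful approach has been through the topology of complex Hurwitz spaces \cite{EVW,LL1,LL2}, and it needs $p>n$. In this paper we determine the distribution for every $n$ and all large $q$, whatever the characteristic.

Fix $n\geq3$. For a smooth, projective, geometrically integral curve $E$ over $\F_q$, of genus $g_E$, let $T_{E,g}$ be the set of isomorphism classes of separable degree $n$ covers $\pi:C\to E$ with $C$ smooth of genus $g$ and with Galois group $S_n$. Put $T_g=T_{\P^1,g}$ and
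$$P(T)=\prod_{i\geq1}\frac1{1-q^{1-i}T^i}.$$

\begin{theorem}\label{T:Main}
There is a $q_0(n)$ such that for every prime power $q\geq q_0(n)$,
$$\lim_{g\to\infty}\frac{\#\{C\in T_g\mid \#C(\F_q)=b\}}{\#T_g}=\operatorname{Prob}(X_1+\dots+X_{q+1}=b),$$
where the $X_i$ are independent copies of the random variable $X$ with generating function
\begin{equation}\label{E:law}
\mathbb E(y^X)=\frac{[T^n]\,\exp\!\big(\frac{(y-1)T}{1-T/q}\big)P(T)}{[T^n]\,P(T)}.
\end{equation}
\end{theorem}

For $n=3$ this is the law found in \cite{Wood}. As there, each $X_i$ counts the points in one fiber, and the base curve can be arbitrary.

\begin{theorem}\label{T:ByPoint}
There is a $q_0(n,g_E)$ such that the following holds for $q\geq q_0(n,g_E)$. Choose $(C,\pi)$ uniformly from $T_{E,g}$. As $g\to\infty$, the numbers $\#\pi^{-1}(z)(\F_q)$, for $z\in E(\F_q)$, converge jointly to independent copies of $X$.
\end{theorem}

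\begin{corollary}\label{C:Average}
For such $q$, the average number of points in a fiber tends to
$$\frac{\sum_{\lambda}d(\lambda)\,q^{\ell(\lambda)}}{\sum_{\lambda}q^{\ell(\lambda)}},$$
where $\lambda$ runs over the partitions of $n$, with $\ell(\lambda)$ parts of $d(\lambda)$ different sizes.
\end{corollary}

This is the value conjectured in \cite{Wood}, so the conjecture holds for large $q$, even without its hypothesis $p>n$. For example, for $n=6$ and $q$ a large power of $2$, $3$ or $5$, the average is
$$1+\frac{q^4+2q^3+3q^2+2q}{q^5+q^4+2q^3+3q^2+3q+1}.$$

These results come from counting extensions of $F=\F_q(E)$. For a place $v$ with residue field of size $q_v$, and an \'etale $F_v$-algebra $L$ of degree $n$, put $\mu_v(L)=|\disc L|_v/\#\Aut(L)$. Let $\kappa=q^{1-g_E}\#\Pic^0(E)/(q-1)$. Discriminants always have even degree.

\begin{theorem}[Bhargava's conjecture]\label{T:Count}
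Let $q\geq q_0(n,g_E)$. For each place $v$ let $\Sigma_v$ be a set of isomorphism classes of \'etale $F_v$-algebras of degree $n$, consisting of all of them for almost all $v$. Let $N_\Sigma(m)$ be the number of isomorphism classes of degree $n$ extensions $K/F$ with Galois group $S_n$, with discriminant of degree $2m$, and with $K\otimes F_v\in\Sigma_v$ for all $v$. Then
$$\lim_{m\to\infty}\frac{N_\Sigma(m)}{q^{2m}}=\kappa\prod_v\Big(1-\frac1{q_v}\Big)\sum_{L\in\Sigma_v}\mu_v(L).$$
\end{theorem}

We prove Theorem~\ref{T:Count} by showing that the $\ell$-adic homology of the space of covers stabilizes, and then applying the trace formula. When $p\leq n$, covers can move without moving their branch points and can degenerate to inseparable maps, so the usual comparison with characteristic $0$ is not available. We replace it with a Lefschetz-type estimate for the locus where one sheet splits off from the cover (Proposition~\ref{P:sheet}). Applying this to one sheet after another shows that the homology in low degrees comes from covers with nodes, and stability follows by induction. The stable homology is then identified with that of a space of polynomials whose points can be counted exactly.

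\subsection{Related Work}
Theorem~\ref{T:Count} is known for all $q$ when $n\leq5$, by Datskovsky and Wright \cite{DW} for $n=3$ and $p\geq5$, and by \cite{BSW} in general. Ellenberg, Venkatesh and Westerland \cite{EVW} introduced the use of homological stability in such problems. Landesman and Levy \cite{LL1,LL2} proved stability for general Hurwitz spaces, and obtained the asymptotic number of $S_n$-extensions of $\F_q(t)$ for $q$ large and prime to $n!$. Also in the tame case, Ma \cite{Ma} bounds the error term for squarefree discriminants, and Santens \cite{Sa} treats the leading constant for other groups. Counts with wild ramification have concerned small degree or groups close to abelian; see for instance \cite{La,GS}. Our proof uses none of these results.

Several ideas in the proof have precedents. Degenerating a plane curve until a line breaks off is Harris's method for the Severi problem \cite{Ha}. Christ, He and Tyomkin \cite{CHT1,CHT2} proved the irreducibility of Severi varieties and Hurwitz spaces in every characteristic by tropical degenerations. Proposition~\ref{P:sheet} combines vanishing conditions at a point, in the spirit of Arbarello \cite{Ar}, with an affine bundle, as in the proof of Sommese's theorem in \cite[\S7.1]{Laz}. The induction with twisted coefficients follows the pattern used for mapping class groups \cite{Iv}. Section~\ref{S:poly} was suggested by Segal's theorem on rational functions \cite{Se} and by the use of rational maps in \cite{GL}. The final sieve is that of Davenport and Heilbronn \cite{DH}.

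\section{Proof of Theorem~\ref{T:ByPoint}}

Assume Theorem~\ref{T:Count}. Since $2g-2=n(2g_E-2)+2m$, it shows that the algebras $K\otimes F_v$ at the rational places become independent as $g\to\infty$, with laws proportional to $\mu_v$. The number of points in the fiber over $v$ is the number $b(L)$ of factors of $L=K\otimes F_v$ of residue degree $1$.

Serre's mass formula \cite{Serre} holds in every characteristic. It shows that the separable field extensions of $\F_q((u))$ with ramification index $i$ and residue degree $f$ have total mass $q^{-f(i-1)}/f$. Summing over \'etale algebras of all degrees gives
$$\sum_L\mu_v(L)\,y^{b(L)}T^{\dim L}=\exp\Big((y-1)\sum_{i\geq1}q^{1-i}T^i\Big)P(T),$$
which is \eqref{E:law}. This proves Theorems~\ref{T:ByPoint} and~\ref{T:Main}. The coefficient of $T^n$ in $P(T)$ is $\sum_\lambda q^{\ell(\lambda)-n}$, and in $q^{1-i}T^iP(T)$ it is the same sum over the $\lambda$ that have a part $i$. Differentiating at $y=1$ gives Corollary~\ref{C:Average}.

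\section{Proof of Theorem~\ref{T:Count}: Stability}

In this section we work over $k=\overline\F_q$. Put $N=\binom n2$, $e=2g_E+2$ and $n'=ne$. Let $t:E\to\P^1$ be any map of degree $e$ that is \'etale over $\infty$. The constants $C,C_1$ and those in $O(\cdot)$ depend only on $n$ and $g_E$.

\subsection{Spaces of Covers}
A locally free algebra of rank $n$ is \emph{curvilinear} if each geometric fiber is generated by one element. From now on a \emph{cover} is a generically \'etale curvilinear $\cO_E$-algebra $A$, or its spectrum. Thus we allow some singular curves. The discriminant has degree $2m$, where $m=-\deg A$. A cover is \emph{full} if its geometric monodromy group is $S_n$. Let $\cX_m$ be the stack of covers and $\cH_m$ the open substack of full ones. As $n\geq3$, the latter is an algebraic space.

For an effective divisor $D$, let $\cA_D$ be the stack of curvilinear $\cO_D$-algebras. Such an algebra with a chosen generator is the same as a monic polynomial over $\cO_D$. Hence $\cA_D$ is smooth of dimension $0$.

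\begin{lemma}\label{L:basic}
\begin{enumerate}
\item The stack $\cX_m$ is of finite type, smooth of dimension $2m$, and smooth over every $\cA_D$. If $\deg\cL\geq m+2g_E$, then $H^1(A\otimes\cL)=0$.
\item In a fixed smooth cover, the curvilinear orders of colength $\delta$ that are maximal outside a fixed finite set form a family of dimension at most $\delta$.
\item Let $G$ be a polynomial of degree at most $b$ in several variables over $k[[u]]$, nonzero modulo $u$. The condition $G\equiv0\pmod{u^s}$ has codimension at least $s/b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) \'Etale covers deform uniquely, so to deform $A$ is to deform its completions $k[[u]][x]/(f)$ at the branch points. These deformations are unobstructed, and their tangent space $k[[u]][x]/(f,f_x)$ has dimension equal to the order of the discriminant. Every deformation over $\cO_D$ comes from deforming $f$. After pullback to a Galois closure, $A$ embeds in a trivial bundle, so its subbundles have degree $\leq0$. This gives boundedness and, by Serre duality, the vanishing.

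(2) Modulo a large divisor, each order is a subspace of codimension $\delta$ in a fixed vector space. Its generators are dense in it, and distinct orders have no common generator.

(3) After a linear change of coordinates, $G$ is a unit times a monic polynomial of degree at most $b$ in the last variable, whatever the values of the others (Weierstrass preparation). A solution agrees with one of its roots to order at least $s/b$.
\end{proof}

Sheaves are constructible $\Ql$-sheaves with $\ell\neq p$, functors are derived, and $\omega_Z$ is the dualizing complex. We use the six operations on stacks \cite{LO}. Homology is
$$H_j(Z;\cF)=H_c^{-j}(Z,\omega_Z\otimes\cF).$$
It is covariant in $Z$, and it vanishes for $j<0$ if $Z$ is smooth and $\cF$ is a sheaf. For a smooth map $\pi:Z\to Z'$ put $\cC(Z)=\pi_!\pi^!\Ql$. The stalks of this complex are the homology of the fibers, and $H_j(Z;\pi^*\cF)=H_j(Z';\cC(Z)\otimes\cF)$. In particular an affine bundle induces an isomorphism on homology. We say that a complex is \emph{local at} a finite set $S\subset E$ if it is pulled back from $\cA_D$ for some $D$ supported on $S$.

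Fix a point $z\in E$ and a uniformizer $u$ at $z$. Let $\tH_m$ parametrize full covers with a generator $\theta$ of $A/u^nA$. Let $\tH_m'$ be the smooth closed subspace where the characteristic polynomial $x^n+a_1x^{n-1}+\dots+a_n$ of $\theta$ has $u^i\mid a_i$ for all $i$. Given a cover in $\cH_{m-N}$ with a generator $\theta$ modulo $u^{2n}$, replace $A$ at $z$ by the order generated by $u\theta$, and replace $\theta$ by $u\theta$. This makes an affine bundle over $\tH_{m-N}$ into an affine bundle over $\tH'_m$. So we get a stabilization map
$$\beta:H_j(\tH_{m-N})\cong H_j(\tH_m')\longrightarrow H_j(\tH_m),$$
also with coefficients that are local away from $z$.

For $Z\to\cH_m$ with $Z$ smooth over $\cA_{nz}$, write $\Rel_j(Z;\cF)$ for the homology of the pullback of the pair $(\tH_m,\tH'_m)$. This pair is pulled back from a pair of affine spaces over $\cA_{nz}$, of relative codimension $n(n+1)/2$. Hence $\Rel_j(Z;\cF)=H_j(Z;\cE\otimes\cF)$ for a complex $\cE\in D^{\leq n(n+1)}$ that is local at $z$.

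\begin{theorem}\label{T:Stable}
There is a constant $C$ such that $\Rel_i(\cH_m;\cG)=0$ whenever $m\geq C(i+1)$ and the sheaf $\cG$ is local at a finite set not containing $z$.
\end{theorem}

\subsection{Splitting Off a Sheet}
Give $t$ weight $1$ and $x$ weight $d$. Let $T$ be a variety carrying a family of polynomials $\phi(t,x)$ whose part of top weight is $\prod_{i=1}^{n'}(x-\alpha_it^d)$, with the $\alpha_i\in k$ distinct. The curve $\phi=0$ in the total space of $\cO_{\P^1}(d)$ is \'etale over $t=\infty$. Call its points there $P_1,\dots,P_{n'}$. The roots $\xi_i=\alpha_it^d+\cdots$ of $\phi$ are Laurent series in $1/t$ whose coefficients are regular functions on $T$.

For a point $y$ of the scheme $T$, let $\dim y$ be the dimension of its closure. Let $C_y$ be the normalization of the geometric curve at $y$, and let $2m(y)$ be the degree of its discriminant over $\P^1$, so that $\chi(\cO_{C_y})=n'-m(y)$. Over a complete discrete valuation ring, after a finite extension, normalizing the total space gives a flat family with smooth generic fiber and reduced special fiber. Hence $m(y)$ can only drop under specialization. We say that a complex $K$ on $T$ has \emph{level at most $s$} if
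$$i+\dim y+m(y)\leq s\qquad\text{whenever } H^i(K_y)\neq0.$$
Without the term $m(y)$ this would be the definition of ${}^pD^{\leq s}$.

\begin{proposition}\label{P:sheet}
Let $\iota:T_1\to T$ be the closed subset on which $\xi_1$ is a polynomial. Then $\iota^!$ raises the level by at most $n'$.
\end{proposition}

\begin{proof}
We may enlarge $k$ to be uncountable. By d\'evissage and passage to finite covers, we may assume that $T$ is normal and irreducible and that $K=j_!\mathcal V[\dim T]$. Here $\mathcal V$ is lisse on a dense open set $j:T^\circ\to T$, which misses $T_1$ and over which the $C_s$ form a smooth family, with $m(s)=m$. We may replace $\phi$ by its irreducible factor with root $\xi_1$, since this can only decrease $n'$ and the differences $m-m(y)$. So these curves are connected. Fix a closed point $y\in T_1$ and put $\delta=m-m(y)$. It suffices to show that $\iota^!K\in{}^pD^{\leq\delta+n'}$ near $y$.

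\emph{A family of affine spaces.} Let $\Sigma\subset C_y$ be the set of points over $\infty$ or over a zero of $\disc\phi$. On each component of $C_y$, of genus $\gamma$ say, choose a divisor of degree $1-\gamma$ away from $\Sigma$ whose class is very general. Over an \'etale neighborhood of $y$ these divisors extend, and define a line bundle $\cM$ of degree $n'-m(y)$. Write $\Omega$ for the dualizing sheaf of a curve. A general line bundle of degree less than $\gamma$ has no sections, and only countably many divisors are supported on $\Sigma$. Therefore:
\begin{enumerate}
\item[(a)] $H^0(C_y,\cM^{-1})=0$, and by semicontinuity the same holds on $C_s$ for all $s$ near $y$;
\item[(b)] on a component of $C_y$ of genus $\gamma$, a nonzero rational section of $\Omega\otimes\cM$ that is regular outside $\Sigma$ has at least $\gamma$ zeros outside $\Sigma$.
\end{enumerate}
For $s\in T^\circ$, let $\Lambda_s$ be the set of sections of $\Omega\otimes\cM(P_2+\dots+P_{n'})$ with residue $1$ at each of $P_2,\dots,P_{n'}$. By (a) and Riemann--Roch it is an affine space of dimension $\delta$. Put $M=2\delta+n'$.

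Let $R$ be a valuation ring, of any rank and with algebraically closed fraction field, mapping to $T$ with generic point in $T^\circ$ and closed point at $y$. Let $\eta$ be a nonzero section of this line bundle on the generic fiber. We claim that its expansion at $P_1$ has the form
\begin{equation}\label{E:taylor}
c\,(b_0+b_1t^{-1}+\cdots),\qquad b_i\in R,\quad\text{with one of $b_0,\dots,b_{M-1}$ a unit.}
\end{equation}
Away from the zeros of $\disc\phi$ the curve is smooth over $R$. So for each component of $C_y$, a scalar multiple of $\eta$ has a nonzero reduction there, which is regular on this smooth locus and whose zeros are specializations of zeros of $\eta$. The section $\eta$ has $2m-m(y)-1$ zeros in all. By (b), at least $\sum\gamma\geq m(y)-n'$ of them specialize outside $\Sigma$. So fewer than $M$ specialize to $P_1$, which proves \eqref{E:taylor}.

In particular, after shrinking $T^\circ$, the first $M$ coefficients embed $\Lambda_s$ in $\A^M$. Let $T'\to T$ be the closure of the graph of $s\mapsto\Lambda_s$, as a map to the Grassmannian of $\delta$-planes in $\P^M$. Let $\Lambda\subset T'\times\A^M$ be the affine part of the universal plane. It is smooth over $T'$ of relative dimension $\delta$, and proper over $T\times\A^M$.

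\emph{The plane contains $0$ exactly over $T_1$.} By constructibility, it suffices to check this at a point $s'\in T'$ whose image $s$ specializes to $y$.

Suppose $0\in\Lambda_{s'}$. Choose valuation rings $R\subset R_1$, with $R$ as above and $R_1$ centered at $s'$. There is an $\eta$ in the generic plane whose first $M$ coefficients lie in the maximal ideal of $R_1$. By \eqref{E:taylor}, so do all of its coefficients. Hence $\eta$ reduces to zero on the component of $C_s$ through $P_1$. Its residues are $1$, so this component contains no other $P_i$. It therefore has degree $1$, and $s\in T_1$.

Suppose conversely that $s\in T_1$. Approach $s'$ from $T^\circ$ along a discrete valuation ring, and let $C_0$ be the reduced special fiber of the normalized family. By (a), there is a section on $C_s$ with the required residues that is zero on the component through $P_1$. It is also a section on $C_0$. By (a) again, $H^1(C_0,\Omega\otimes\cM)=H^0(C_0,\cM^{-1})^\vee=0$, so the section lifts with the same residues. Thus $0\in\Lambda_{s'}$.

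\emph{Conclusion.} Let $K'$ be the extension of $\mathcal V[\dim T]$ by zero to $T'$. Let $K''$ be the direct image on $T\times\A^M$ of the $!$-pullback of $K'[-\delta]$ to $\Lambda$. It is the extension by zero of a perverse lisse sheaf on $\Lambda|_{T^\circ}$, so it lies in ${}^pD^{\leq0}$. The subvariety $T\times\{0\}$ is cut out by $M$ equations, so the $!$-restriction of $K''$ to it lies in ${}^pD^{\leq M}$ \cite[4.1.10]{BBD}. By base change and the previous step, this restriction is $\iota_*\iota^!K[-\delta]$. So $\iota^!K\in{}^pD^{\leq M-\delta}$, as required.
\end{proof}

\subsection{Covers with Nodes}
Choose a point $z_1\neq z$, and suppose that neither point lies over $t=\infty$. Let $\cH^\flat_m$ parametrize full covers that are \'etale over $z_1$ and $t^{-1}(\infty)$, with orderings of these fibers. Let $\Gamma\to\cH_m^\flat$ parametrize in addition a point of $E$, outside $\{z\}\cup t^{-1}(\infty)$, with an ordered \'etale fiber. This is a smooth family of affine curves with a section. The curves are connected because the covers are full. Hence
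$$\cC(\Gamma)=\Ql\oplus\cR[1]$$
for a sheaf $\cR$.

Let $S$ be a finite set containing $z$, $z_1$ and $t^{-1}(\infty)$. A \emph{node} of a cover is a point of $E\setminus S$ over which it is \'etale except for one ordinary double point with \'etale branches. Let $W_r\to\cH^\flat_m$ parametrize covers with $r$ distinct ordered nodes. Normalizing them identifies $W_r$ with the space of covers in $\cH^\flat_{m-r}$ with $r$ distinct unramified points outside $S$ and a pair of sheets over each. So $W_r$ is smooth of dimension $2m-r$. The map $W_1\to\cH_m^\flat$ is unramified, and its $(l+1)$-fold fiber power is a disjoint union of copies of the $W_r$ with $r\leq l+1$. Let $\cQ$ be the total complex of the augmented \v Cech complex
$$\cdots\to\omega_{W_1\times_{\cH^\flat_m}W_1}\to\omega_{W_1}\to\omega_{\cH_m^\flat},$$
each term being pushed forward to $\cH_m^\flat$ with compact supports.

\begin{proposition}\label{P:nodes}
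Let $\cF\in D^{\leq0}$ be local at $S$, and let $a\geq0$. Then
$$H_c^{-j}\big(\cH_m^\flat,\cQ\otimes\cF\otimes\cC(\Gamma)^{\otimes a}\big)=0\qquad\text{for } j\leq\frac m{4eN}-O(1).$$
\end{proposition}

\begin{proof}
Take $d$ large in terms of all the data.

\emph{Step 1: an affine cone.} For $\lambda\neq0$ let $E_\lambda\to\P^1$ be the map $\lambda t$; we keep $t$ as the name of the coordinate on the target. Write $t_*\cO_E=\bigoplus\cO(-e_i)$ and rescale the $i$th basis element by $\lambda^{e_i}$. This extends $E_\lambda$ to a flat $\Gm$-equivariant family over $\A^1$, in which $E_0$ is a union of $e$ lines, disjoint away from $t=0$.

Assign distinct numbers $\alpha_1,\dots,\alpha_{n'}$ to the sheets over $t=\infty$. Let $Y$ parametrize a value of $\lambda$, a tuple of $a$ points of $\A^1$, and a polynomial $f=x^n+a_1x^{n-1}+\dots+a_n$ with $a_i\in H^0(E_\lambda,\cO(id))$ that has the assigned roots over $\infty$. This is an affine space on which $\Gm$ acts with positive weights. The norm $\phi$ of $f$ to $k[t,x]$ is a family as in Proposition~\ref{P:sheet}. Let $B$ be the algebra defined by $f$.

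Let $V$ parametrize a point of the fiber power $\Gamma^a$, a section $x$ of $A\otimes t^*\cO(d)$ with values $\alpha_i$ over $\infty$, and $\lambda\neq0$. By Lemma~\ref{L:basic}(1) it is an affine bundle over $\Gamma^a\times\Gm$, of dimension $m+n'd+a+O(1)$. Taking the characteristic polynomial of $x$ and the $t$-coordinates of the $a$ points, and rescaling by $\lambda$, gives an equivariant map $V\to Y$. Let $K$ be the direct image with compact supports of $\cQ_V\otimes\cF$, where $\cQ_V$ is the $!$-pullback of $\cQ$. It suffices to prove the vanishing for $H_c^{-j}(Y,K)$.

Let $\iota:L\to Y$ be the closed cone on which all the $\xi_i$ are polynomials. For an equivariant complex on an affine cone, cohomology with compact supports is the costalk at the vertex. Therefore
$$H_c^*(Y,K)=H_c^*(L,\iota^!K).$$
Since $E$ is connected and $e\geq2$, we have $\lambda=0$ on $L$. So $L$ injects into the affine space of dimension $n'd+a$ that records the $\xi_i$ and the $a$ points.

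\emph{Step 2: the level.} Our covers have discriminant degree $2m_1$ over $\P^1$, with $m_1=m+O(1)$. Let $\varphi$ be the dimension of the fiber of $V\to Y$ over $y$. Then $\dim y+\varphi\leq\dim V$, and $\varphi\leq m_1-m(y)$ by Lemma~\ref{L:basic}(2). The stalk at $y$ of the direct image of $\omega_V\otimes\cF$ lies in degrees at most $2\varphi-2\dim V$. So this direct image has level at most
$$s_0=m_1-\dim V=-n'd-a+O(1).$$
The argument uses neither fullness nor any property of $\cF$ except $\cF\in D^{\leq0}$. It applies to the $W_r$ as well, since normalizing $r$ marked nodes lowers both $m_1$ and the dimension by $r$. Hence $K$ has level at most $s_0$. Applying Proposition~\ref{P:sheet} to each sheet in turn, and noting that $m(y)=0$ on $L$, we get
\begin{equation}\label{E:perv}
\iota^!K\in{}^pD^{\leq-n'd-a+O(1)}.
\end{equation}

\emph{Step 3: removing a small set.} Let $\mu(t)$ be the monic polynomial on $Y$ whose roots are those of the discriminant of $E_\lambda$, the finite values of $\lambda t$ on $S$, and the $a$ marked points. On $L$, let $\Pi=\prod(\xi_i-\xi_j)$, the product being over the $eN$ pairs of sheets that lie over a common line of $E_0$. Call a root of $\Pi$ \emph{good} if it is simple and not a root of $\mu$, and \emph{bad} otherwise. Let $L^\circ$ be the open set where the bad roots have total multiplicity at most $m/2$.

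For $\Pi$ to vanish to order $s$ at a given point is a condition of codimension at least $s/eN$ on the $\xi_i$, and at least $2$ if $s\geq2$. So a bad root of multiplicity $s$ costs at least $s/2eN$, even after letting its position vary. As $d$ is large, such conditions are independent up to total order $m+2$. Thus $\dim(L\setminus L^\circ)\leq n'd+a-m/4eN$. By \eqref{E:perv}, this set contributes nothing in the stated range. It remains to improve \eqref{E:perv} by $m/4eN$ near each closed point $y\in L^\circ$.

\emph{Step 4: the local structure.} Work \'etale locally near $y$. The norm of $\disc f$ to $k[t]$ is, up to a constant, the product of a quadratic factor for each good root $t_\nu$ and a monic factor $\Delta$ of degree at most $m$. At $y$ the curve has a node over $t_\nu$. Let $\varepsilon_\nu$ be the critical value of $f$ near this node, so that the node persists exactly where $\varepsilon_\nu=0$.

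Take $M\geq3$ large in terms of $\cF$. Let $J$ parametrize $\lambda$, the $a$ points, $\Delta$, and $f$ modulo $(\Delta\mu)^M$, subject to the condition that the norm of $\disc f$ is $\Delta$ times a unit. Then
\begin{equation}\label{E:model}
Y\longrightarrow J\times\textstyle\prod_\nu\A^1,\qquad\text{with last coordinates }\varepsilon_\nu,
\end{equation}
is smooth at $y$. Indeed, $f$ can be prescribed freely modulo $(\Delta\mu)^M$. If the node over $t_\nu$ joins sheets $i$ and $j$, consider the polynomial that equals
$$(\Delta\mu)^M\,\frac{\xi_i-\xi_j}{t-t_\nu}\prod_l(x-\xi_l)$$
on their line of $E_0$, where $l$ runs over the other $n-2$ sheets over this line, and that is zero on the other lines. It is a tangent vector to $Y$ that changes $\varepsilon_\nu$ and no other coordinate of \eqref{E:model}.

A point of $V$ consists of a point of $Y$ with $\lambda\neq0$, an algebra $A\supset B$, and $a$ points of $\Gamma$. Over the roots of $\Delta\mu$ we have $B\subset A\subset\Delta^{-1}B$. So the possible $A$ there, their nodes, the points of $\Gamma$ and the complex $\cF$ depend only on the point of $J$. Near $t_\nu$, either $A=B$, or $\varepsilon_\nu=0$ and $A$ is the normalization. Thus, if we ignore fullness and nilpotents, $V$ is the pullback under \eqref{E:model} of a disjoint union of spaces $V_I\times\A^I$. Here $I$ is the set of $\nu$ at which $A=B$, and $V_I$ lies over $J$. Comparing discriminants gives $\#I\geq m/2$.

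Fullness is also pulled back. For $H\subset S_{n'}$, let $Y_H$ be the closed set where the monodromy group over $\P^1$ lies in $H$. Equivalently, the $H$-invariant tensors in $B^{\otimes n'}$ (over $k[t]$), evaluated on the sheets at $\infty$, are polynomials in $t$. The covers that are not full are those lying over certain of the $Y_H$. We claim that near $y$,
\begin{equation}\label{E:mono}
Y_H=Z_H\cap\{\varepsilon_\nu=0\text{ for all $\nu$ whose transposition is not in $H$}\},
\end{equation}
with $Z_H$ pulled back from $J$. This may be checked on the completion at $y$. Over an Artinian quotient of the local ring, the sheets of the split curve at $y$ lift uniquely to sections away from the roots of $\Pi\mu$. The value of a tensor is a polynomial exactly when it has no polar part at any of these roots. At $t_\nu$ this is no condition if the transposition lies in $H$. Otherwise it says, set-theoretically, that the two sheets stay on separate branches, that is, $\varepsilon_\nu=0$. At the remaining roots the condition depends only on the completion of $B$ with its labelled sheets. By Hensel's lemma this is determined by $f$ modulo $(\Delta\mu)^3$. This proves \eqref{E:mono}.

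\emph{Step 5: the gain.} Fix $I$, and let $K_I$ be the corresponding summand of $K$. Some pair of sheets is joined by $r\geq m/2eN$ of the nodes in $I$. Let $\A^r$ be the factor of $\A^I$ belonging to all these nodes. The augmented \v Cech complex of a disjoint union is a tensor product, so
$$\cQ_V=\cQ'\boxtimes\cN^{\boxtimes r},\qquad\cN=\operatorname{cone}(\omega_{\{0\}}\to\omega_{\A^1}),$$
where $\cQ'$ is the same construction for the covers with these $r$ nodes normalized. We have $H_c^*(\A^1,\cN)=0$, and the stalk of $\cN$ at $0$ lies in degrees $\leq-1$.

By \eqref{E:mono}, the full covers meet each fiber $\A^r$ in the empty set, in all of $\A^r$, or in $\A^r\setminus\{0\}$. In each case the cohomology with compact supports of $\cN^{\boxtimes r}$ lies in degrees $\leq1-r$. Everything is equivariant for the scaling of $\A^r$. So the $!$-restriction of $K_I$ to the origin of $\A^r$ is its direct image with compact supports along $\A^r$. By the argument of Step 2, applied to $\cQ'$, this restriction has level at most $s_0+1-r$. Now $L$ lies in the locus where these $r$ coordinates vanish. Applying Proposition~\ref{P:sheet} on that locus improves \eqref{E:perv} by $r-1$ near $y$, which finishes the proof.
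\end{proof}

\subsection{Proof of Theorem~\ref{T:Stable}}
We show, by induction on $i$ and then on $a$, that
\begin{equation}\label{E:ind}
\Rel_i(\cH^\flat_m;\cG\otimes\cR^{\otimes a})=0\qquad\text{for } m\geq C_1(2i+a+2)
\end{equation}
and all sheaves $\cG$ local away from $z$. We take $C_1\geq N$ so large that Proposition~\ref{P:nodes} gives vanishing for $\cE\otimes\cG$ in degree $i+a$, on $\cH^\flat_{m'}$ for every $m'\geq m-N$.

Fix $i,a,m,\cG$, and enlarge $S$ so that $\cG$ is local at $S\setminus\{z\}$. Coefficients that are not written are $\cF=\cG\otimes\cR^{\otimes a}$. Call a complex \emph{small} if it is an iterated extension of complexes $\cG'\otimes\cR^{\otimes a'}[s]$, where $\cG'$ is a sheaf local away from $z$, $s\geq0$, $a'\leq a+s$ and $(s,a')\neq(0,a)$. The inductive hypothesis gives the following.
\begin{enumerate}
\item[(I)] For $m'\geq m-N$ and $j\leq i$, the functor $\Rel_j(\cH^\flat_{m'};-)$ kills small complexes.
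\item[(II)] For $l\geq1$, $m'\geq m-N-l$ and $j\leq i-l$, it kills small complexes and every $\cG'\otimes\cR^{\otimes a}$.
\end{enumerate}
Removing from $\Gamma$ its fiber over a fixed point of $E$ replaces $\cR$ by an extension of $\cR$ by a sheaf local at that point. If we remove an ordered fiber, fixed or moving, the extension is by a constant sheaf.

\emph{Step 1: adding a node is surjective.} Let $m-N<m'\leq m$, and consider $W_r\to\cH^\flat_{m'}$ and the normalization map $W_r\to\cH^\flat_{m'-r}$. Ordering the $r$ marked fibers gives a finite \'etale cover of $W_r$. This is a tower of $r$ curves over $\cH^\flat_{m'-r}$, each obtained from $\Gamma$ by removing fibers. The curve $\Gamma$ of the nodal cover is also obtained from that of its normalization by removing the marked fibers. So the fiberwise homology of the tower with coefficients in $\cF$ maps to $\cF$, and the homotopy fiber of this map is small. By (I), (II) and transfer,
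\begin{align*}
\Rel_i(W_r)&\cong\Rel_i(\cH^\flat_{m'-r})&&\text{if } m'-r\geq m-N,\\
\Rel_{i-l}(W_r)&=0&&\text{if } l\geq1\text{ and }r\leq l+1.
\end{align*}
The complex $\cR^{\otimes a}[a]$ is a summand of $\cC(\Gamma)^{\otimes a}$. So Proposition~\ref{P:nodes} and the \v Cech spectral sequence show that
$$\sigma:\Rel_i(\cH^\flat_{m'-1})\cong\Rel_i(W_1)\longrightarrow\Rel_i(\cH^\flat_{m'})$$
is surjective. Normalizing one node commutes with forgetting the marking of another. Hence the surjection $\sigma^N$ is the map $\Rel_i(\cH^\flat_{m-N})\cong\Rel_i(W_N)\to\Rel_i(\cH^\flat_m)$. We will show that it is zero.

\emph{Step 2: adding an $n$-fold point is zero.} Let $E'\subset E$ be an open set that meets $S$ only in $z$, on which $u$ is regular and has no other zero. For large $d$, let $O$ parametrize triples $(A,P,x)$ with $A\in\cH^\flat_{m-N}$, $P\in E'$, and $x$ a section of $A\otimes t^*\cO(d)$ that generates $A$ at $z$ and at $P$. Taking $\theta=x$ makes $O$ into a pair. Define a map of pairs $\psi:O\to\tH^\flat_m$ by replacing $A$ at $P$ with the order generated by $\mathfrak m_Px$, and taking $(u-u(P))x$ as the generator at $z$. We give $O$ the coefficients $\psi^*\cF$.

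The fiberwise homology of $O\to\tH^\flat_{m-N}\times E'$ maps to $\cF$. This map is an isomorphism over $P=z$. Over every other $P$ its homotopy fiber is small, because the generators of a curvilinear algebra form a connected variety. By (I) and (II), $\Rel_i(O)\cong\Rel_i(\cH^\flat_{m-N})$. The slice $P=z$ is an affine bundle over $\tH^\flat_{m-N}$, so it supplies all of $\Rel_i(O)$. But $\psi$ maps this slice into $\tH'_m$. Hence $\psi$ is zero on $\Rel_i$.

For $P\in E'\setminus\{z\}$, with uniformizer $w$, let $\cH(P)$ parametrize covers in $\cH^\flat_{m-N}$ with an ordered \'etale fiber over $P$. Let $\psi_P:\cH(P)\to\cH^\flat_m$ replace $A$ at $P$ with the order generated by $(\alpha_1w,\dots,\alpha_nw)$. Restrict $\psi$ to this $P$ and to those $x$ that agree with $(\alpha_1,\dots,\alpha_n)$ to high order at $P$. We obtain $\psi_P$, up to an affine bundle and the multiplication of $\theta$ by a unit. So $\psi_P$ is zero on $\Rel_i(\cH(P);\psi_P^*\cF)$.

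\emph{Step 3: an $n$-fold point deforms to $N$ nodes.} Choose $\gamma_1,\dots,\gamma_n$ so that the $N$ ratios $(\gamma_j-\gamma_l)/(\alpha_j-\alpha_l)$ are distinct. For $\tau\neq0$, the order generated by $(\alpha_jw+\gamma_j\tau)_j$ has $N$ nodes. Let $T$ be an \'etale neighborhood of $\tau=0$ over which the zeros of its Vandermonde determinant near $P$ form a finite flat subscheme of $(E\setminus S)\times T$. Let $O'$ parametrize trivializations of $A$ over this subscheme. Then $O'$ is \'etale over $\cH^\flat_{m-N}\times T$, and its fiber over $0$ is $\cH(P)$. Inserting our order gives a map $O'\to\cH^\flat_m$ that extends $\psi_P$ and factors through $W_N$ where $\tau\neq0$.

The map $\omega_{\cH(P)}\to\omega_{O'}|_{\cH(P)}$ is pulled back from the point $0\in T$, so it is zero. By the localization sequence, each class on $\cH(P)$ is homologous in $O'$ to a class on $\{\tau\neq0\}$. With Step 2, this shows that $\sigma^N$ kills the image of $\Rel_i(\cH(P);\psi_P^*\cF)$ in $\Rel_i(\cH^\flat_{m-N})$.

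Every cover is \'etale over one of any $2m+1$ points $P$. So the sum of the direct images of the corresponding sheaves $\psi_P^*\cF$ surjects onto $\cF$. By (II) the kernel has $\Rel_{i-1}=0$, and hence these images span. Thus $\sigma^N=0$, which proves \eqref{E:ind}.

Finally, the spaces $\cH_m^\flat$, for finitely many choices of $t$ and $z_1$, form an \'etale cover of $\cH_m$. Each $\cG$ is a quotient of the sum of the direct images of its pullbacks to them, and the kernel is again local away from $z$. By \eqref{E:ind} with $a=0$, the group $\Rel_i(\cH_m;\cG)$ embeds in $\Rel_{i-1}$ of the kernel. Induction on $i$ completes the proof. \qed

\section{Proof of Theorem~\ref{T:Count}: Counting}

\subsection{Spaces of Polynomials}\label{S:poly}
We continue to work over $k$. Let $S\supset t^{-1}(\infty)$ be a finite set, and let $\cL$ be a line bundle of degree $d$. A polynomial $f=x^n+a_1x^{n-1}+\dots+a_n$ with $a_i\in H^0(\cL^i)$ defines an algebra $B=\bigoplus_{i<n}\cL^{-i}$. Let $U(\cL,\delta)$ parametrize $f$ together with a curvilinear algebra $A\supset B$ of colength $\delta$ that equals $B$ near $S$. Equivalently, it parametrizes $A$ of degree $-m=\delta-Nd$ with a section $x$ of $A\otimes\cL$ that generates at $S$.

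The determinant of $B\to A$ vanishes on a divisor $I$ of degree $\delta$, and $A\subset B(I)$. Whether a submodule of $B(I)/B$ gives a curvilinear algebra depends only on $f$ modulo $3I$. Let $Z(\delta,S)$ parametrize the local data $(I,\,f\bmod 3I,\,A)$. It depends on $\cL$ only through its restriction to $E\setminus S$. If $D$ is supported on $S$ and $d\geq3\delta+\deg D+2g_E$, then $U(\cL,\delta)\to Z(\delta,S)$ is an affine bundle, and it remains one if we prescribe $f$ modulo $D$.

For $d$ large, $U(\cL,\delta)$ is smooth over the stack of pairs $(A,x)$ on any given divisor away from $S$. Indeed, pairs $(A,x)$ deform without obstruction on formal discs, and $f$ can then be chosen to agree with their characteristic polynomials to high order. In particular $Z(\delta,S)$ is smooth.

The divisor $I$ is cut out by $\det(1,x,\dots,x^{n-1})$. This is a form of degree $N$ in $x$ that is nonzero on every curvilinear algebra, and on an \'etale algebra it is the reduced form $\prod(x_i-x_j)$. By Lemma~\ref{L:basic}(3), for $I$ to have multiplicity $s$ at a given point has codimension at least $s/N$. The codimension is also at least $2$ if $s\geq2$. Hence the locus where the multiple points of $I$ have total multiplicity at least $s$ has codimension at least $s/2N$. It also follows that $Z(\delta,S)$ is connected: on a dense open set, $I$ consists of $\delta$ distinct unramified points, over each of which two values of $x$ agree.

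Put $N'=eN$. Let $\Phi=t^{-1}(s_*)$ be an unramified fiber disjoint from $S$. Multiplying $x$ by $t-s_*$ identifies $Z(\delta-N',S)$ with the closed subvariety of $Z(\delta,S)$ where $x$ vanishes on $\Phi$. Write $\Rel'_i(\delta,S)$ for the homology of this pair.

\begin{lemma}\label{L:delta}
We have $\Rel'_i(\delta,S)=0$ for $\delta\geq4N'(i+1)$.
\end{lemma}

\begin{proof}
We use induction on $i$, for all $S$ at once. Let $O\subset Z(\delta-N',S)\times Z(N',S\cup\Phi)$ be the open set where the two divisors are disjoint. Taking the union gives an \'etale map of pairs $O\to Z(\delta,S)$. In both members of the pair, the complement of its image has codimension at least $(\delta-3N')/2N\geq4i+1$, and so does not affect $\Rel'_i$. The $(l+1)$-fold fiber power of $O$ is a smooth family of pairs $Z(\delta',S')$ with $\delta'\geq\delta-(l+1)N'$. For $l\geq1$ it therefore has $\Rel'_{i-l}=0$. So $\Rel'_i(O)\to\Rel'_i(\delta,S)$ is surjective.

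Next, adding a point $P\notin\Phi$ to $S$ does not change $\Rel'_i(\delta-N',S)$. The locus that is removed is stratified by the multiplicity $s\geq1$ of $I$ at $P$. Each stratum is the product of $Z(\delta-N'-s,S\cup\{P\})$ with a variety of local data at $P$, and has codimension $c\geq s/N$. By induction the first factor has $\Rel'_j=0$ for $j\leq i-c$. So the stratum contributes only in degrees at least $(i-c+1)+2c\geq i+2$.

Apply this to the fibers of $O$ over the connected variety $Z(N',S\cup\Phi)$. We find that $\Rel'_i(O)\cong\Rel'_i(\delta-N',S)$, and that any one fiber supplies all of this group. Take the fiber where the second datum is $A=\cO^n$, $x=(t-s_1)(\alpha_1,\dots,\alpha_n)$ along another unramified fiber $t^{-1}(s_1)$. Up to an affine bundle and an automorphism, its map to $Z(\delta,S)$ factors through the map
$$U(\cL,\delta-N')\to Z(\delta,S),\qquad(A,x)\mapsto(A,(t-s)x),$$
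with $s=s_1$ and $\deg\cL$ large. As $s$ runs over $\A^1\setminus t(S)$, these maps of pairs all induce the same map on homology. For $s=s_*$ that map is zero.
\end{proof}

Now let $D$ be an effective divisor over $\F_q$ containing $t^{-1}(\infty)$, let $f_0$ be a monic polynomial of degree $n$ over $\cO_D$, and let $z$ be a closed point outside $D$. Let $S$ be the support of $D+z$. Let $\tH_m(f_0)$ parametrize full covers with a generator modulo $nz$ and a generator modulo $D$ with characteristic polynomial $f_0$. Theorem~\ref{T:Stable} applies at each geometric point of $z$, the other data giving a local complex in $D^{\leq2n\deg D}$. So $\beta$ is an isomorphism on $H_j(\tH_m(f_0))$ for $m\geq C(j+2+2n\deg D)$.

Trivialize $\cL$ near $S$. Let $V(\cL,\delta)\subset U(\cL,\delta)$ be the locus of full covers with $f\equiv f_0$ modulo $D$.

\begin{proposition}\label{P:compare}
Let $\delta\geq4N'(j+2)$, let $d=\deg\cL$ be large in terms of $j,\delta,D,z$, and put $m=Nd-\delta$. Then both maps
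$$Z(\delta,S)\longleftarrow V(\cL,\delta)\longrightarrow\tH_m(f_0)$$
are isomorphisms on $H_j$.
\end{proposition}

\begin{proof}
For the first map, it suffices to show that in each fiber of the affine bundle over $Z(\delta,S)$, the $f$ that do not define full covers have codimension at least any given $r$ once $d$ is large. Work over a large finite field $\F_Q$ over which the fiber is defined. The reductions of $f$ at the places of degree $r$ outside $S$ and $I$ are uniform and pairwise independent. By Chebyshev's inequality, all but a proportion $O_r(Q^{-r})$ of the $f$ exhibit every separable factorization type at these places. The corresponding Frobenius elements lie in one coset of the geometric monodromy group, and one of them is the identity. So this group meets every conjugacy class of $S_n$, and equals $S_n$. Letting $Q\to\infty$ gives the codimension.

For the second map, put $V^{a,c}=V(\cL(az+c\Phi),\delta+cN')$. Keeping $x$ fixed as a rational section gives commuting maps $V^{a,c}\to V^{a+1,c}$ and $V^{a,c}\to V^{a,c+1}$. The first changes $A$ at $z$ as $\beta$ does, and keeps the local data in $Z$. The second keeps $A$, and changes the local data as in Lemma~\ref{L:delta}. For fixed $a$ and large $c$, the space $V^{a,c}$ is an affine bundle over $\tH_{m+aN\deg z}(f_0)$. For fixed $c$ and large $a$, it has the same $H_j$ as $Z(\delta+cN',S)$. Taking the direct limit in the two orders gives
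$$\varinjlim_aH_j\big(\tH_{m+aN\deg z}(f_0)\big)=\varinjlim_{a,c}H_j(V^{a,c})=\varinjlim_cH_j\big(Z(\delta+cN',S)\big).$$
The two outer systems are constant, by Theorem~\ref{T:Stable} and Lemma~\ref{L:delta}. The group $H_j(V^{0,0})$ maps isomorphically to the right side, and therefore to the left side.
\end{proof}

\subsection{Betti Numbers}
We use Katz's bound \cite[Theorem 12]{Katz}: a closed subscheme of $\A^M$ defined by $R$ equations of degree at most $b$ has compactly supported Betti numbers with sum at most $3(b+2)^{M+R}$. Below, $c$ denotes a constant that may also depend on $S$ and $D$.

\begin{lemma}\label{L:Betti}
For $d\geq1$, the compactly supported Betti numbers of $U(\cL,\delta)$ have sum at most $c\,C^{d+\delta}$. The same holds if we prescribe $f$ modulo $D$, or require a generically \'etale cover with a given geometric monodromy group, or both.
\end{lemma}

\begin{proof}
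The sum is subadditive in stratifications, is unchanged by affine bundles, and does not decrease under finite \'etale covers. Regard $B$ as a free $k[t]$-module of rank $n'$. In a suitable basis its structure constants are polynomials in $t$ of degree $O(d)$, whose coefficients have bounded degree in the $O(d)$ coefficients of $f$. Encode $A$ by the monic determinant $h(t)$ of $B\to A$ and the Hermite normal form of $hA\subset B$, and stratify by the degrees of the diagonal entries. The conditions that $A$ contains $B$ and is a ring are boundedly many divisibilities by monic polynomials. Adjoin the quotients as new variables.

The algebra $A$ is curvilinear exactly when $\bigwedge^2_A\Omega_{A/\cO_E}=0$. This says that the maximal minors $G_i\in k[t]$ of a presentation matrix of bounded size generate the unit ideal. Stratify by their degrees, and adjoin polynomials $b_i$, of a sufficiently large degree $O(d+\delta)$, with $\sum b_iG_i=1$. This gives an affine bundle. The conditions at $S$ and $D$ affect only $c$.

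To impose monodromy, stratify by the first point $t_0$, in a fixed list of $O(d)$ points, over which $B$ is \'etale over $k[t]$. Adjoin the $n'$ homomorphisms $B\to k[t]/(t-t_0)^r$ given by the sheets, which is a finite \'etale cover. The monodromy group over $\P^1$ lies in $H\subset S_{n'}$ exactly when the $H$-orbit sums of basis tensors in $B^{\otimes n'}$ have polynomial values. These values are algebraic functions of bounded degree, integral over $k[t]$, with poles of order $O(d)$. By taking norms, for a suitable $r=O(d)$ such a function is a polynomial as soon as it agrees with one of the allowed degree modulo $(t-t_0)^r$. The loci with exact monodromy group are then bounded by induction on $H$.

There are polynomially many strata. Each has been described by $O(d+\delta)$ equations of bounded degree in $O(d+\delta)$ variables, so Katz's bound applies.
\end{proof}

Both $\tH_m(f_0)$ and $Z(\delta,S)$ carry affine bundles of the kind in the lemma, with $d=m+c$ and $d=3\delta+c$ respectively. By Theorem~\ref{T:Stable} and Lemma~\ref{L:delta}, in computing $H_j$ we may assume that $m$ and $\delta$ are at most $Cj+c$. After enlarging the constants, both spaces therefore have
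$$\dim H_j\leq c\,C^j\qquad\text{for all $m$ and $\delta$.}$$

For $Z$ smooth over $\F_q$, the trace formula expresses $q^{-\dim Z}\#Z(\F_q)$ as the alternating sum of the traces of Frobenius on the $H_j(Z)$. By \cite{De}, the eigenvalues on $H_j$ have absolute value at most $q^{-j/2}$. Assume from now on that $q>C^2$. Then the terms with $j>j_0$ are uniformly small for both of our spaces as $j_0\to\infty$. Given $j_0$ and a large $m$, choose the least $\delta\geq4N'(j_0+2)$ with $\delta\equiv-m\pmod N$, and choose $\cL$ over $\F_q$ of degree $(m+\delta)/N$. By Proposition~\ref{P:compare}, the terms with $j\leq j_0$ agree. Hence
\begin{equation}\label{E:limits}
\lim_{m\to\infty}\frac{\#\tH_m(f_0)(\F_q)}{q^{\dim\tH_m(f_0)}}=\lim_{\delta\to\infty}\frac{\#Z(\delta,S)(\F_q)}{q^{\dim Z(\delta,S)}},
\end{equation}
once we know that the right side exists and does not depend on $\cL$.

\subsection{The Euler Product}
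Assume also that $q\geq2N$. For a curvilinear $\cO_v$-algebra $A$ with nonzero discriminant, put $\mu_v(A)=|\disc A|_v/\#\Aut(A)$. Give $A$ its Haar probability measure, and let $\gamma(A)$ be the measure of the set of generators. The non-generators are the zeros modulo $v$ of a nonzero form of degree $N$, so $\gamma(A)\geq1-N/q_v$. Put
$$c_{v,j}=\sum_A\mu_v(A)\vol\{x\in A:\ \cO_v[x]\text{ has colength }j\},\qquad M_v=\sum_jc_{v,j}=\sum_A\mu_v(A).$$

We change variables as in \cite{Serre}. The map from $x\in A$ to its characteristic polynomial has Jacobian of absolute value $|\disc A|_v\,q_v^{-j}$ where the colength is $j$. So the average number of curvilinear algebras containing $\cO_v[x]/(f)$ with colength $j$, over all monic $f$, is $q_v^{-j}c_{v,j}$. For $j=0$ the same computation shows that the $f$ defining a given $A$ have measure $\gamma(A)\mu_v(A)$. Thus $c_{v,0}=1$, and the $A$ that are not \'etale have total mass $O(1/q_v)$.

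The \'etale $A$ are weighted like the conjugacy classes of $S_n$. In such an $A$, each pair of sheets preserved by Frobenius contributes $q_v^{-1}+O(q_v^{-2})$ to the volume for $j=1$, and a random permutation preserves one pair on average. Therefore
\begin{equation}\label{E:local}
c_{v,1}=q_v^{-1}+O(q_v^{-2}),\qquad\sum_{j\geq2}c_{v,j}=O(q_v^{-2}).
\end{equation}

For large $d$, the dimension of $U(\cL,\delta)$ is $\delta$ less than that of the space of all $f$. By the Chinese remainder theorem, the ratio on the right of \eqref{E:limits} is thus the coefficient of $w^\delta$ in
$$\prod_{v\notin S}\sum_jc_{v,j}w^{j\deg v}=G(w)\prod_v\big(1-(w/q)^{\deg v}\big)^{-1}.$$
By \eqref{E:local}, the series $G(w)$ so defined has absolutely summable coefficients. By Riemann--Roch, the coefficients of the last product tend to $\kappa$. So the limit is $\kappa G(1)$. If $n_{f_0}(A)$ is the number of generators modulo $D$ with characteristic polynomial $f_0$, then \eqref{E:limits} reads
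$$\lim_{m\to\infty}q^{-2m}\sum_{A\in\cH_m(\F_q)}\gamma(A_z)\,n_{f_0}(A)=\kappa\prod_{v\in S}(1-q_v^{-1})\prod_{v\notin S}(1-q_v^{-1})M_v.$$

For each $v$ in $D$, let $\Theta_v$ be a set of algebras defined by a condition modulo $D$. For all other $v$, let $\Theta_v$ be the set of all algebras. Divide the last formula by the number of generators of $\cO_D[x]/(f_0)$, and sum over the $f_0$ that satisfy the conditions. Then let $\deg z\to\infty$, so that $\gamma(A_z)\to1$ uniformly. We obtain
\begin{equation}\label{E:orders}
\lim_{m\to\infty}\frac{\#\{A\in\cH_m(\F_q)\mid A_v\in\Theta_v\text{ for all }v\}}{q^{2m}}=\kappa\prod_v(1-q_v^{-1})\,\mu_v(\Theta_v).
\end{equation}

\subsection{From Orders to Fields}
Maximal orders are curvilinear, and maximality at $v$ is a condition modulo $2v$. Let $o_j$ be the number of curvilinear orders of colength $j$ in a given maximal order over $\cO_v$. The generators of such an order have measure at least $q_v^{-j}/2$ in the maximal order. These sets are disjoint and consist of non-generators. So $\sum_{j\geq1}o_jq_v^{-j}\leq2N/q_v$, which gives $o_j\leq2Nq_v^{j-1}$ and
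$$\sum_{j\geq1}o_jq_v^{-2j}=O(q_v^{-2}).$$
Thus the non-maximal orders have mass $O(q_v^{-2})$. By \eqref{E:orders}, we have $\#\cH_m(\F_q)\ll q^{2m}$. Normalizing at $v$ then shows that $\ll q^{2m}q_v^{-2}$ covers are non-maximal at $v$, uniformly in $m$ and $v$. As $\sum q_v^{-2}$ converges, \eqref{E:orders} remains true when we impose maximality at every place.

By Hensel's lemma, the isomorphism class of a maximal order is a congruence condition. This handles the places where $\Sigma_v$ is finite or has finite complement. The total mass is finite, so any $\Sigma_v$ can be approximated from inside and outside by such sets. This proves Theorem~\ref{T:Count} for extensions whose geometric monodromy group is $S_n$.

The remaining extensions with Galois group $S_n$ have geometric monodromy group $A_n$, so no inertia group is generated by a transposition. Being ramified at a given point, other than by a smooth point with ramification index $2$, is a condition of codimension at least $2$ on $\cX_m$. Discriminant order $s$ has codimension at least $s/(2n-2)$, by Lemma~\ref{L:basic}. Letting the points vary, we see that these covers form a family of dimension at most $2m-m/2n$. By Lemma~\ref{L:Betti} and the trace formula, there are $\ll C^mq^{2m-m/2n}$ of them over $\F_q$. This is $o(q^{2m})$ when $q>C^{2n}$, which completes the proof of Theorem~\ref{T:Count}. \qed

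\section{Further Directions and Conjectures}

We have not treated small $q$. Theorem~\ref{T:Stable} and Proposition~\ref{P:compare} hold in every characteristic with no further hypothesis, but the unstable homology is controlled only by an exponential bound. The results above, together with the known cases $n\leq5$, support the following form of the conjectures of Bhargava and Wood.

\begin{conjecture}
Theorems~\ref{T:ByPoint} and~\ref{T:Count} hold for every $n\geq3$, every prime power $q$ and every curve $E$.
\end{conjecture}

A first step would be to make $q_0$ independent of $g_E$. The dependence enters our argument through the auxiliary map $t$.

It is also natural to ask about other monodromy groups of order divisible by $p$. Our argument relies on a numerical feature of $S_n$: the space of covers has dimension $2m$, while splitting all the sheets costs only $m+O(1)$ in Proposition~\ref{P:sheet}. The other Weyl groups, whose covers also acquire a node when two equal reflections collide, seem to be the next cases to try.

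\end{document}
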